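\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Optimal packings of spanning structures in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $n^{-c}\le p\le 1-n^{-c}$, the random graph $G(n,p)$ contains as many edge-disjoint copies of any regular spanning graph of bounded degree as its minimum degree permits.
This follows from a general decomposition theorem.
A sparse pseudorandom regular graph decomposes into given spanning graphs of bounded degree, in which no degree is rare, if and only if their degree sequences can be made to add up.
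For the complete graph, this proves a conjecture of Glock, Joos, Kim, K\"uhn and Osthus which generalises the Oberwolfach problem.
\end{abstract}
\maketitle

\section{Introduction}

Much is now known about when a random graph first contains a given spanning structure.
A theorem of Riordan~\cite{Ri} gives the threshold for many graphs, and the results of Frankston, Kahn, Narayanan and Park~\cite{FKNP} and of Park and Pham~\cite{PP} locate every threshold up to a logarithmic factor.
Kahn, Narayanan and Park~\cite{KNP} removed this factor for the square of a Hamilton cycle.
Espuny D\'iaz and Person~\cite{EP} did so for a general class of graphs, which includes the cyclic ladder $C^e_{4,n}$ and the cycle $K_{r,2,n}$ of copies of $K_r$ in which consecutive cliques share an edge.
Zhukovskii~\cite{Zh} then obtained sharp thresholds for many regular graphs.

Far less is known about how many edge-disjoint copies of such a structure the random graph contains.
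For Hamilton cycles the answer is $\lfloor\delta(G(n,p))/2\rfloor$, by work of Knox, K\"uhn and Osthus~\cite{KKO}, Krivelevich and Samotij~\cite{KS} and K\"uhn and Osthus~\cite{KO}.
For general graphs of bounded degree, Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} obtained packings which cover all but a small proportion of a dense quasirandom graph (see also~\cite{EJ}).

Exact results have relied on special features of the graphs being packed.
They are known for trees of bounded degree~\cite{JKKO}, for graphs with many leaves~\cite{ABCT} and for $2$-regular graphs.
The last case contains the Oberwolfach problem, solved for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO} and, for arbitrary collections of $2$-factors in dense typical graphs, by Keevash and Staden~\cite{KeS}.
The authors of~\cite{GJKKO} conjectured that $K_n$ decomposes into \emph{any} regular spanning graphs of bounded degree whose degrees sum to $n-1$.
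Such graphs may be expanders, so one cannot cut them into small pieces and appeal to results about designs.

In this paper we prove this conjecture and solve the packing problem for regular graphs in random graphs of polynomially small density.
Call an $n$-vertex graph \emph{$(\Delta,\gamma)$-admissible} if it has an edge, has maximum degree at most $\Delta$, and every degree which occurs in it occurs at least $\gamma n$ times.
Regular graphs of positive bounded degree are admissible, and so are the graphs $K_{r,2,n}$.

\begin{theorem}\label{thm:random}
For all $\Delta,\gamma>0$ there are $c,C>0$ such that, if $n^{-c}\le p\le1-n^{-c}$, then a.a.s.\ $G=G(n,p)$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H_1,\dots,H_t$ are regular $n$-vertex graphs whose degrees are at most $\Delta$ and sum to at most $\delta(G)$, then $G$ contains edge-disjoint copies of $H_1,\dots,H_t$.
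\item If $H$ is a $(\Delta,\gamma)$-admissible $n$-vertex graph which is not regular, then $G$ contains at least $e(G)/e(H)-C$ edge-disjoint copies of $H$.
If the differences between the degrees of $H$ have greatest common divisor $1$, then it contains $\lfloor e(G)/e(H)\rfloor$ such copies.
\end{enumerate}
\end{theorem}

Thus the largest number of edge-disjoint squares of Hamilton cycles is exactly $\lfloor\delta(G)/4\rfloor$, and for spanning ladders ($n$ even) it is $\lfloor\delta(G)/3\rfloor$.

Our second result is deterministic.
An $n$-vertex graph is \emph{$(\eps,p,h)$-typical} if every set $S$ of at most $h$ vertices has $(1\pm\eps)p^{|S|}n$ common neighbours.

\begin{theorem}\label{thm:typical}
For all $\Delta,\gamma>0$ there are $\eps,c,h,n_0>0$ such that the following holds.
Let $G$ be a $d$-regular $(\eps,p,h)$-typical graph on $n\ge n_0$ vertices with $p\ge n^{-c}$, and let $H_1,\dots,H_t$ be $(\Delta,\gamma)$-admissible $n$-vertex graphs.
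Then $G$ decomposes into copies of $H_1,\dots,H_t$ if and only if there are bijections $\sigma_i\colon V(G)\to V(H_i)$ with $\sum_i d_{H_i}(\sigma_i(v))=d$ for every vertex $v$.
\end{theorem}

Taking $G=K_n$ and $p=1$ gives the conjecture from~\cite{GJKKO}.

\begin{corollary}
For every $\Delta$ and all sufficiently large $n$, the graph $K_n$ decomposes into any regular $n$-vertex graphs whose degrees are at most $\Delta$ and sum to $n-1$.
\end{corollary}

We stress that our exponent $c$ is small, so we do not reach the densities at which a single copy appears.

The proof follows the scheme `reserve, absorb, boost, pack, cover' of Delcourt and Postle~\cite{DP} and Keevash~\cite{Ke}; regularity boosting originates in~\cite{GKLO}.
Two ingredients make the scheme work for arbitrary spanning graphs, and both rest on exchanging the images of two vertices, an operation also used for absorption in~\cite{BMPP}.
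The first is a random copy of $H$ which uses all edges of the host with almost the same probability, even if the host is only typical to within a constant error.
The second is an absorber which uses nothing about the graphs beyond the neighbourhoods of their vertices.

The paper is organised as follows.
In Section~\ref{sec:general} we state three lemmas and derive a general theorem from them.
In Section~\ref{sec:applications} we deduce Theorems~\ref{thm:random} and~\ref{thm:typical}.
Section~\ref{sec:remarks} contains some remarks, and the three lemmas are proved in the Appendix.

\section{A general theorem for decompositions}\label{sec:general}

Fix $\Delta\ge2$ and $\gamma>0$, and write `admissible' for `$(\Delta,\gamma)$-admissible'.
Choose constants from right to left so that
\[
c\ll b_1\ll b_2\ll b_3\ll b_4\ll c_0\ll\eps\ll1/h\ll\gamma,1/\Delta .
\]
All asymptotics are for $n\to\infty$, and implicit constants depend only on $\Delta$ and $\gamma$.
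We omit rounding where it is immaterial.
An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$.
We write $\Gamma(S)$ for the common neighbourhood of a set $S$ and $d_G$ for the degree function of $G$.
The \emph{oscillation} of a function is the difference between its largest and smallest values.

A graph is \emph{$p$-typical} if it is $(\eps+o(1),p,h)$-typical.
A \emph{pattern} for an admissible graph $H$ is a function $a\colon V(G)\to\{0,\dots,\Delta\}$ which takes each value $j$ as often as $H$ has vertices of degree $j$.
A copy of $H$ \emph{follows} $a$ if its degree function is $a$.
The pair $(G,a)$ is \emph{$p$-typical} if
\[
|\Gamma(S)\cap U|=(1\pm(\eps+o(1)))p^{|S|}|U|
\]
whenever $|S|\le h$ and $U$ is a non-empty level set of $a$.

We use two simple facts for $p\ge n^{-c_0}$.
First, if $G$ is $p$-typical and $a$ is a uniformly random pattern, then w.v.h.p.\ $(G,a)$ is $p$-typical, by Chernoff's bound.
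Second, typicality survives the deletion of a subgraph of maximum degree $o(p^hn)$, and a change of $a$ at $o(p^hn)$ vertices.

Our general theorem is as follows.
Congruence modulo $0$ means equality.

\begin{theorem}\label{thm:main}
Let $G$ be a $p$-typical $n$-vertex graph with $p\ge n^{-c}$ such that $d_G$ has oscillation at most $n^{0.6}$.
Let $H_1,\dots,H_t$ be admissible with $\sum_ie(H_i)=e(G)$.
Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is regular, and there are patterns $a_i$ for $H_i$ with $\sum_ia_i=d_G$.
\item All the $H_i$ equal one graph $H$, and $d_G(v)\equiv tm\pmod g$ for all $v$, where $m$ is a degree of $H$ and $g$ is the greatest common divisor of the differences between its degrees.
\end{enumerate}
Then, for large $n$, the graph $G$ decomposes into copies of $H_1,\dots,H_t$.
\end{theorem}

The first lemma embeds one graph, part of which may already be placed.
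A map from $V(H)$ to $V(G)$ \emph{respects} $a$ if it sends each vertex $x$ into $U_x\coloneqq a^{-1}(d_H(x))$.

\begin{lemma}\label{lem:embed}
Let $a$ be a pattern for an admissible graph $H$, and let $(G,a)$ be $p$-typical with $p\ge n^{-c_0}$.
Let $J$ be a graph on $V(H)$ with $\Delta(J)\le2\Delta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $X_0\subseteq V(H)$ and $|X_0|\le p^hn/\log n$, then every injection $X_0\to V(G)$ which respects $a$ extends to a bijection which respects $a$ and maps each edge of $J$ not contained in $X_0$ to an edge of $G$.
\item There is a random embedding $\varphi$ of $J$ in $G$ which respects $a$ and has the following property.
If $|Y|\le2\Delta+2$ and $\psi$ is an embedding of $J[Y]$ which respects $a$, then
\[
\PP[\varphi|_Y=\psi]=(1\pm O(\eps))\,p^{-e(J[Y])}\prod_{y\in Y}|U_y|^{-1}.
\]
\end{enumerate}
\end{lemma}

The second lemma packs almost all of the graphs.

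\begin{lemma}\label{lem:pack}
Let $2b_3\le b\le c_0$.
Let $G$ be $p$-typical, and suppose that $d_G$ has oscillation $O(n^{1-b})$.
If $H_1,\dots,H_s$ are admissible and $\sum_ie(H_i)\le e(G)-n^{2-b_3}$, then $G$ contains edge-disjoint copies of $H_1,\dots,H_s$ such that the degree function of the remaining graph has oscillation $O(n^{1-b})$.
\end{lemma}

The third lemma provides the absorber.
The \emph{type} of a vertex consists of its degree and the multiset of degrees of its neighbours.

\begin{lemma}\label{lem:absorb}
Let $G$ be $p$-typical with $p\ge n^{-c}$, and let $L_0\subseteq R\subseteq G$ with $\Delta(R)\le2n^{1-b_1}$.
Let $\tau$ be a type of positive degree, and let $(H_i)_{i\in I}$ be $n^{1-b_1/4}$ admissible graphs, each with $\Omega(n)$ vertices of type $\tau$.
Then there is $A\subseteq G-R$ such that $d_A+d_{L_0}$ has oscillation at most $n^{0.6}$ and, for every $L\subseteq R$ with $d_L=d_{L_0}$, the graph $A\cup L$ decomposes into copies of the graphs $(H_i)_{i\in I}$.
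\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $t=\Theta(pn)$, since each $H_i$ has $\Theta(n)$ edges.

\emph{Sorting the graphs.}
The \emph{degree set} of a graph is the set of degrees occurring in it.
There are at most $2^{\Delta+1}$ degree sets.
Hence there is $b=2^jb_4$, with $0\le j\le2^{\Delta+1}$, such that each degree set belongs either to at most $n^{1-b}$ of the graphs or to at least $n^{1-b/2}$ of them.
In the first case we call the degree set, and these graphs, \emph{rare}.
Let $g$ be the greatest common divisor of all differences between two members of one non-rare degree set, with $g=0$ if all these differences vanish.

In case (b) no graph is rare.
In case (a), compose all the given patterns with one uniformly random permutation of $V(G)$.
They still sum to $d_G$, and w.v.h.p.\ every pair $(G,a_i)$ is $p$-typical.
Fix such patterns for the rare graphs.
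In both cases, however we choose patterns for the other graphs,
\begin{equation}\label{eq:congruence}
\sum_{i=1}^ta_i(v)\equiv d_G(v)\pmod g\qquad\text{for all }v.
\end{equation}

Let $I_0$ index $n^{1-b/2}$ graphs of each non-rare degree set.
Every admissible graph has $\Omega(n)$ vertices of some type of positive degree, so one such type $\tau$ serves for $\Omega(t)$ of the remaining non-rare graphs.
Among these, choose disjoint index sets $I_A$ and $I_1$ of sizes $n^{1-b_1/4}$ and $n^{1-b_2}$.
Put $I_C\coloneqq I_0\cup I_1$, and let $I_B$ index all other non-rare graphs.
Choose an even integer $d'=\Theta(n^{1-b_2})$ such that
\[
n^{2-b_3}\le\sum_{i\in I_C}e(H_i)-\frac{d'n}2\le2n^{2-b_3}.
\]

\emph{The reserve and the absorber.}
Form $R$ by keeping each edge of $G$ independently with probability $n^{-b_1}$, and put $q\coloneqq pn^{-b_1}$.
By Chernoff's bound we may assume that $R$ is $q$-typical and $\Delta(R)\le2n^{1-b_1}$.
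As $d'=o(q^hn)$, repeated use of Lemma~\ref{lem:embed}(i) gives $d'/2$ edge-disjoint Hamilton cycles in $R$.
Delete them to obtain $L_0$, so that $d_{L_0}=d_R-d'$.

Apply Lemma~\ref{lem:absorb} with $I=I_A$ to obtain $A$; note that $\Delta(A)=O(n^{1-b_1/4})$.
By Lemma~\ref{lem:embed}(i), the rare graphs can be embedded edge-disjointly in $G-R-A$, one at a time, following their patterns.
Let $G_1$ be what is left of $G-R-A$.

\emph{Packing most of the graphs.}
The graph $G_1$ is $p$-typical, and
\[
d_{G_1}=d_G-d'-(d_A+d_{L_0})-\sum_{i\text{ rare}}a_i
\]
has oscillation $O(n^{1-b})$.
Moreover, $e(G_1)=\sum_{i\in I_B\cup I_C}e(H_i)-d'n/2$.
So Lemma~\ref{lem:pack} packs the graphs $(H_i)_{i\in I_B}$ into $G_1$.
The remaining graph $L_1$ has $\Theta(n^{2-b_3})$ edges and $d_{L_1}$ has oscillation $O(n^{1-b})$.
In particular, $\Delta(L_1)=O(n^{1-b_3})$.

\emph{Correcting the degrees.}
Choose independent uniformly random patterns $a_i$ for $i\in I_C$.
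We may assume that they have the following properties, each of which holds w.v.h.p.
\begin{itemize}
\item Every pair $(R,a_i)$ is $q$-typical.
\item The function $\sum_{i\in I_C}a_i$ has oscillation at most $n^{0.6}$.
\item If $u\ne v$ and $j,j'$ lie in one non-rare degree set, then $a_i(u)=j$ and $a_i(v)=j'$ for $\Omega(n^{1-b/2})$ indices $i\in I_0$.
\item If $u\ne v$, and $j$ and $j'$ are the degrees of a vertex of type $\tau$ and of one of its neighbours, then $a_i(u)=j$ and $a_i(v)=j'$ for $\Omega(|I_1|)$ indices $i\in I_1$.
\end{itemize}
Put $D\coloneqq d'+d_{L_1}-\sum_{i\in I_C}a_i$.
The values of $D$ sum to zero, so they are all $O(n^{1-b})$.
The function $d_A+d_{L_0}$ is a sum of patterns for the graphs in $I_A$, so \eqref{eq:congruence} shows that $D\equiv0\pmod g$.
If $g=0$, then $D=0$.

If $g>0$, write $D$ as a sum of functions $g(\one_u-\one_v)$ in which each vertex occurs $O(n^{1-b})$ times.
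Write $g$ as a sum of $O(1)$ differences $j'-j$ within non-rare degree sets.
If $a_i(u)=j$ and $a_i(v)=j'$, then exchanging these two values adds $(j'-j)(\one_u-\one_v)$ to $a_i$.
We make the $O(n^{2-b})$ required exchanges one at a time, with $i\in I_0$.
We never change a value twice, and never use a pattern which has already been changed $n^{1-b/2}\log n$ times.
These rules exclude only $o(n^{1-b/2})$ indices at each step, so this is possible.

In either case we now have patterns such that every pair $(R,a_i)$ is $q$-typical and
\begin{equation}\label{eq:exact}
\sum_{i\in I_C}a_i=d'+d_{L_1}.
\end{equation}

\emph{Covering and absorbing.}
Fix $j,j'$ as in the last item above.
Assign each edge $uv$ of $L_1$ to some $i\in I_1$ with $a_i(u)=j$ and $a_i(v)=j'$, so that each index receives a matching of at most $n^{1-b_3+b_2}\log n$ edges.
This can be done greedily, since only $o(|I_1|)$ indices are excluded at each step.
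Each $H_i$ with $i\in I_1$ has an induced matching of $\Omega(n)$ edges whose ends have degrees $j$ and $j'$.
Map part of it onto the matching assigned to $i$, respecting $a_i$.

Now use Lemma~\ref{lem:embed}(i) to embed the graphs $(H_i)_{i\in I_C}$ one at a time, following their patterns, with all other edges taken from the unused part of $R$.
The lemma applies because the used part of $R$ has maximum degree $O(n^{1-b_2})=o(q^hn)$.
These copies cover $L_1$ and a subgraph $R'$ of $R$, and $R'$ is $d'$-regular by~\eqref{eq:exact}.
So $L\coloneqq R-R'$ satisfies $d_L=d_{L_0}$.
The uncovered edges of $G$ are those of $A\cup L$, which decomposes into the graphs $(H_i)_{i\in I_A}$.
\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:applications}

\subsection{Typical graphs}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
A decomposition clearly yields the bijections.
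Conversely, the bijections give patterns $a_i\coloneqq d_{H_i}\circ\sigma_i$ which sum to $d_G$, and we apply Theorem~\ref{thm:main}(a).
\end{proof}

\subsection{Random graphs}

Let $G=G(n,p)$ with $n^{-c}\le p\le1-n^{-c}$.
By Chernoff's bound, a.a.s.\ $G$ is $p$-typical, and between any two sets of at least $n^{0.85}$ vertices it has at least $n^{1.6}$ edges.
These properties allow us to adjust its degrees.

\begin{lemma}\label{lem:factor}
Let $1\le M\le n^{0.55}$.
Let $f\colon V(G)\to\ZZ$ have even sum, with $0\le f\le M$ everywhere and $f(v)\ge M/\log n$ for all but at most $n^{0.9}$ vertices.
Then $G$ has a subgraph $F$ with $d_F=f$.
\end{lemma}

\begin{proof}
Take $F$ with $d_F\le f$ and as many edges as possible, so $e(F)\le n^{1.55}$.
The vertices with $d_F<f$ span no edge of $G-F$, so there are fewer than $n^{0.85}$ of them.
If $d_F\ne f$, then by parity there are $x,y$, possibly equal, with $d_F+\one_x+\one_y\le f$.

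Choose disjoint sets $X'$ and $Y'$ of $pn/4$ neighbours in $G-F$ of $x$ and of $y$, respectively, which avoid $x$ and $y$ and consist of vertices with $d_F\ge M/\log n$.
Let $X$ and $Y$ be their neighbourhoods in $F$, with $x$ and $y$ removed.
Both have size $\Omega(pn/\log n)$, so $G-F$ has an edge $uv$ with $u\in X$ and $v\in Y$.
Take $u'\in X'$ and $v'\in Y'$ with $uu',vv'\in F$.
The five edges $xu',u'u,uv,vv',v'y$ are distinct.
Replacing $uu',vv'$ by $xu',uv,v'y$ enlarges $F$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Put $\sigma\coloneqq\sqrt{np(1-p)}$.
A.a.s.\ all degrees of $G$ are $np\pm2\sigma\sqrt{\log n}$, and $\delta(G)\le np-\sigma\sqrt{\log n}$ (see~\cite[Chapter~3]{Bo}).
By Bernstein's and Markov's inequalities, a.a.s.\ at most $n^{0.9}$ vertices have degree below $np-\frac12\sigma\sqrt{\log n}$.

For (i), discard any edgeless graphs and add Hamilton cycles to the collection until its degree sum $s$ is $\delta(G)-1$ or $\delta(G)$.
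Note that $sn$ is even.
Lemma~\ref{lem:factor} applies to $f=d_G-s$ with $M=\sigma\log n$.
The graph $G-F$ is $s$-regular and $p$-typical, so Theorem~\ref{thm:main}(a) decomposes it.

For (ii), let $m$ and $g\ge1$ be as in Theorem~\ref{thm:main}(b).
If $g=1$, delete fewer than $e(H)$ edges, forming a subgraph of bounded degree, so that $e(H)$ divides the number of remaining edges.
Then apply Theorem~\ref{thm:main}(b).

In general, put $t\coloneqq\lfloor(e(G)-gn)/e(H)\rfloor$ and $N\coloneqq e(G)-te(H)$, so that $gn\le N=O(n)$.
Choose $f(v)\in[g]$ with $f(v)\equiv d_G(v)-tm\pmod g$.
Since $mn\equiv2e(H)$, we have $\sum_vf(v)\equiv2N\pmod g$.
So, by adding multiples of $g$ as evenly as possible, we may assume that $\sum_vf(v)=2N$ and $1\le f=O(1)$.
Delete the subgraph given by Lemma~\ref{lem:factor}.
By Theorem~\ref{thm:main}(b), the rest decomposes into $t=e(G)/e(H)-O(1)$ copies of $H$.
\end{proof}

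\section{Concluding remarks}\label{sec:remarks}

\subsection{Rare degrees}

Theorem~\ref{thm:typical} is false without some condition on how often each degree occurs.
Suppose that $H_1$ and $H_2$ are $r$-regular apart from two adjacent vertices of degrees $r-1$ and $r+1$.
Suppose also that the other graphs are regular, and that the total number of edges is $\binom n2$.
The degree sequences can be made to add up.
However, in a decomposition of $K_n$ the two special vertices of $H_1$ and those of $H_2$ would occupy the same pair, whose edge would be used twice.

\subsection{The density}

A single ladder appears at density $n^{-2/3}$~\cite{EP}, and the square of a Hamilton cycle appears at density $n^{-1/2}$~\cite{KNP}.
We do not know whether Theorem~\ref{thm:random}(i) holds for these graphs at densities within a factor $n^{o(1)}$ of their thresholds.

\appendix

\section{Proof of Lemma~\ref{lem:embed}}

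We embed by a sequence of perfect matchings, as Alon and F\"uredi~\cite{AF} do.
The matchings lie in small random clusters, an idea related to~\cite{KMP}.
For (ii), take $X_0=\varnothing$.
Put $k\coloneqq n^{1/(20\Delta+20)}$, so that $kp^h\ge k^{1/2}$.

\textbf{Groups.}
The Hajnal--Szemer\'edi theorem~\cite{HS} states that a graph of maximum degree at most $D$ has a proper $(D+1)$-colouring whose class sizes differ by at most one.
Apply it to the square of $J$, restricted to the vertices outside $X_0$ with a given degree in $H$.
This splits $V(H)\setminus X_0$ into $O(1)$ \emph{classes} of size $\Omega(n)$, in each of which any two vertices have distance at least $3$ in $J$.

Partition each class uniformly at random into \emph{groups} of fixed sizes between $k$ and $2k$, and list the groups $X_1,X_2,\dots$ class by class.
Independently, partition the unoccupied part of each level set of $a$ uniformly at random into sets $V_j$, where $|V_j|=|X_j|$ and $V_j\subseteq U_x$ for $x\in X_j$.
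W.v.h.p.,
\begin{equation}\label{eq:groups}
|\Gamma(S)\cap V_j|=(1\pm2\eps)p^{|S|}|V_j|\qquad\text{for all $j$ and all $S$ with }|S|\le h.
\end{equation}

The \emph{parents} of a vertex $x$ are its neighbours in $J$ which lie in $X_0$ or in earlier groups; let $d_x$ be their number.
Different vertices of a group have no common parent.
Call $x\in X_j$ \emph{exceptional} if it has a parent in $X_0$, or if one of its parents lies in the same group as some other parent of a vertex of $X_j$.
The expected number of the first kind is $O(kp^h/\log n)$.
If we reveal the groups of the $O(k)$ parents one at a time, each repeats a group with probability $O(k^2/n)$.
Hence, w.v.h.p.\ every group has $o(kp^h)$ exceptional vertices.
Fix partitions with this property which satisfy~\eqref{eq:groups}.

\textbf{The process.}
We map $X_j$ bijectively onto $V_j$ for $j=1,2,\dots$ in turn, and we may abort.
For $x\in X_j$, let $C(x)$ be the set of vertices of $V_j$ adjacent to the images of all parents of $x$.
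By~\eqref{eq:groups}, $|C(x)|=(1\pm2\eps)p^{d_x}|V_j|$.
We show that there are constants $10\le K_1\le K_2\le\cdots$, all $O(1)$, with the following property.
If $X_j$ lies in the $i$-th class and we have not aborted, then
\begin{equation}\label{eq:step}
\PP[\varphi(x)=v\mid\text{past}]=\frac{1\pm K_i\eps}{p^{d_x}|V_j|}\qquad\text{for all }x\in X_j\text{ and }v\in C(x).
\end{equation}
Together with~\eqref{eq:groups}, this gives
\begin{equation}\label{eq:hit}
\PP[\varphi(x)\in\Gamma(S)\mid\text{past}]=(1\pm2K_i\eps)p^{|S|}
\end{equation}
for every set $S$ of at most $2\Delta$ vertices from the later sets $V_{j'}$.

Suppose that this holds for the earlier classes, and put $m\coloneqq|V_j|$ and $K_0\coloneqq10$.
For $S\subseteq V_j$ with $|S|\in\{1,2\}$, let
\[
Z(S)\coloneqq\sum_{x\in X_j}p^{-|S|d_x}\,\one[S\subseteq C(x)].
\]
The exceptional vertices contribute $o(m)$.
The parents $y$ of the other vertices lie in distinct groups.
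So, by~\eqref{eq:hit}, until the process aborts, the indicators of the events $\varphi(y)\in\Gamma(S)$ can be sandwiched between two families of independent Bernoulli variables with means $(1-2K_{i-1}\eps)p^{|S|}$ and $(1+2K_{i-1}\eps)p^{|S|}$.
As $Z(S)$ is increasing in these indicators, Chernoff's bound shows that w.v.h.p.\ either we have already aborted or $Z(S)=(1\pm O(K_{i-1}\eps))m$ for all $S$.
If this estimate fails, we abort.

Otherwise, give the pair $(x,v)$ weight $1/|C(x)|$ for each $v\in C(x)$.
The weights at each $x$ sum to $1$.
The weights at $v$ sum to some $\beta(v)=1\pm O(K_{i-1}\eps)$, and $\beta$ has mean $1$.
For each pair $\{v,v'\}\subseteq V_j$ and each $x$ with $v,v'\in C(x)$, move the signed amount
\[
\frac{\beta(v)-\beta(v')}m\cdot\frac{p^{-2d_x}}{Z(\{v,v'\})}
\]
from $(x,v)$ to $(x,v')$.
The weights now sum to $1$ at every $x$ and at every $v$, and each has changed by $O(K_{i-1}\eps)/(p^{d_x}m)$.
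By Birkhoff's theorem, they are the marginals of a random perfect matching, which we use to extend $\varphi$.
This gives~\eqref{eq:step} with $K_i=O(K_{i-1})$.
W.v.h.p.\ the process never aborts, which proves (i).

\textbf{The distribution.}
Let $P$ be the set of parents of vertices of $Y$ which lie outside $Y$.
Suppose first that the vertices of $Y\cup P$ lie in distinct groups.
With probability $(1+o(1))\prod_{y\in Y}|V_{j(y)}|/|U_y|$, each $\psi(y)$ lies in the set $V_{j(y)}$ matched with the group of $y$.

Given this, follow the process.
Each $z\in P$ must be mapped into the common neighbourhood of the $\psi$-images of the $c_z$ vertices of $Y$ of which it is a parent.
By~\eqref{eq:hit}, this has conditional probability $(1\pm O(\eps))p^{c_z}$.
If all earlier requirements are met, then $\psi(y)\in C(y)$, so~\eqref{eq:step} applies to each $y\in Y$.
Since $\sum_yd_y-\sum_zc_z=e(J[Y])$, the product of these probabilities is the expression in (ii).

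The vertices of $Y\cup P$ fail to lie in distinct groups with probability $O(k/n)$.
In that case $\varphi|_Y=\psi$ has probability $O((k/n)^{|Y|})$, so this contributes $o(n^{-|Y|})$.
Conditioning on the success of the whole procedure changes probabilities by $n^{-\omega(1)}$, and (ii) follows.\qed

\section{Proof of Lemma~\ref{lem:pack}}

Throughout this section $G$ is $p$-typical with $p\ge n^{-c_0}$.
Let $F$ be a graph with at most $2\Delta+7$ vertices, and let $F'$ be an induced subgraph.
Adding one vertex at a time shows that any two embeddings of $F'$ in $G$ have the same number of extensions to $F$, up to a factor $1\pm O(\eps)$.
So the restriction to $F'$ of a uniformly random embedding of $F$ is \emph{nearly uniform}, meaning that all its probabilities are within a factor $1\pm O(\eps)$ of uniform.

For $w\colon E(G)\to\mathbb R$, let $\|w\|$ be the mean of $|w|$.
Say that $w$ has \emph{zero degrees} if it sums to zero at every vertex.
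For an even cycle $C=v_1v_2\dots v_{2\ell}$, put $w(C)\coloneqq w(v_1v_2)-w(v_2v_3)+\dots-w(v_{2\ell}v_1)$.

\begin{claim}\label{claim:cycles}
If $w$ has zero degrees and $C$ is a uniformly random $4$-cycle in $G$, then $\EE|w(C)|\ge\|w\|/8$.
\end{claim}

\begin{proof}
Let $C'=v_1\dots v_6$ be a uniformly random $6$-cycle, and let $s$ be the sign of $w(v_1v_2)$.
Then $\EE[s\,w(v_1v_2)]=(1\pm O(\eps))\|w\|$.

For $j\in\{2,3,4\}$, the path $v_1\dots v_{j+1}$ is nearly uniform.
Replacing it by a uniform path changes $\EE[s\,w(v_jv_{j+1})]$ by $O(\eps)\|w\|$.
For a uniform path, sum over the last vertex.
As $w$ has zero degrees, this sum equals minus the total weight of the edges from $v_j$ to the earlier vertices of the path.
There are about $pn$ choices for the last vertex, so the expectation is $O(\|w\|/(pn))$.
The other two edges of $C'$ are symmetric to these.
Hence $\EE|w(C')|\ge\EE[s\,w(C')]\ge\|w\|/2$.

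Now embed at random a $6$-cycle together with a further vertex joined to $v_1$, $v_3$ and $v_5$.
The $6$-cycle and the three $4$-cycles of this graph are nearly uniform, and the alternating sum over the former is the total of the alternating sums over the latter.
So $\EE|w(C')|\le4\,\EE|w(C)|$.
\end{proof}

The next claim reduces the constant error in Lemma~\ref{lem:embed}(ii) to a much smaller one.

\begin{claim}\label{claim:boost}
Suppose that all degrees of $G$ are within a factor $1\pm\eta$ of their mean, where $1/n\le\eta=o(1)$.
Every admissible graph $H$ has a random copy $H'$ in $G$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\PP[e\in H']=(1\pm O(\eta))e(H)/e(G)$ for every edge $e$ of $G$;
\item $\EE\,d_{H'}(v)=2e(H)/n\pm1/n$ for every vertex $v$;
\item any two vertices have $O(1/(pn))$ common neighbours in $H'$ in expectation.
\end{enumerate}
\end{claim}

\begin{proof}
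Choose $\Omega(n)$ \emph{sites} $\{x,y\}$, which are disjoint pairs of vertices of $H$ with the same positive degree, so that all chosen vertices are at distance at least $3$ from each other.
Obtain $J$ from $H$ by joining, at each site, $x$ to $N_H(y)$ and $y$ to $N_H(x)$.
Take a uniformly random pattern $a$, conditioned on $(G,a)$ being $p$-typical, and then take $\varphi$ from Lemma~\ref{lem:embed}(ii).
Averaging over $a$ shows that $\varphi|_Y$ is nearly uniform whenever $|Y|\le2\Delta+2$.

After seeing $\varphi$, we may exchange $\varphi(x)$ and $\varphi(y)$ at any set of sites.
The result is a copy of $H$ inside $\varphi(J)$ which follows $a$.
So every rule for choosing these sites, randomised or not, gives a random copy satisfying (ii) and (iii).
The vectors $(\PP[e\in H'])_e$ arising from such rules form a compact convex set $\mathcal K$.
All its members have the same sum $\kappa(v)=\EE\,a(v)$ at each vertex $v$.

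Put $z_0\coloneqq e(H)/e(G)$ and $\beta\coloneqq\kappa-z_0d_G$.
Then $\beta=O(\eta)$, and $\beta$ has mean zero.
Start with weight $z_0$ on every edge.
For each pair $\{u,v\}$ and each $u'\in\Gamma(\{u,v\})$, move the amount $(\beta(u)-\beta(v))/(n|\Gamma(\{u,v\})|)$ from $vu'$ to $uu'$.
This gives a vector $z^*=(1\pm O(\eta))z_0$ with vertex sums $\kappa$.
It suffices to prove that $z^*\in\mathcal K$.

If not, there is $w$ with $w\cdot(z-z^*)>0$ for all $z\in\mathcal K$.
Every $z-z^*$ has zero degrees, so after an orthogonal projection we may assume that $w$ has zero degrees.
In particular $w$ sums to zero, and so $w\cdot z^*=O(\eta)n\|w\|$.
For the same reason, the image of each edge of $J$ has expected weight $O(\eps)\|w\|$.

Consider the rule which, at each site, chooses the alternative of smaller weight.
At a site $\{x,y\}$ with images $u,v$, the two alternatives differ in weight by
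\[
D\coloneqq\sum_{x'\in N_H(x)}f(\varphi(x'))-\sum_{y'\in N_H(y)}f(\varphi(y')),\qquad\text{where }f(u')\coloneqq w(uu')-w(vu').
\]
Let $Y\coloneqq\{x,y\}\cup N_H(x)\cup N_H(y)$.
Add to $J[Y]$ a non-adjacent twin $x''$ of some $x'\in N_H(x)$, and embed the resulting graph uniformly at random.
This gives two nearly uniform embeddings of $J[Y]$.
Their values of $D$ differ by the alternating sum over the image of the $4$-cycle $xx'yx''$, which is nearly uniform.
So Claim~\ref{claim:cycles} gives $\EE|D|\ge\|w\|/30$.

The smaller of two numbers is their mean minus half their distance.
Hence the vector $z$ of this rule satisfies $w\cdot z\le(O(\eps)-\Omega(1))n\|w\|<w\cdot z^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Let $G_0\coloneqq G$, and obtain $G_i$ from $G_{i-1}$ by deleting a random copy of $H_i$ given by Claim~\ref{claim:boost}.
Put $p_i\coloneqq p\,e(G_i)/e(G)$ and $z_i\coloneqq e(H_i)/e(G_{i-1})$.
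Then $p_i\ge n^{-b_3}$ and $\sum_iz_i=O(\log n)$, and there are $O(n)$ steps.
For $|S|\le h$, let
\[
Y_i(S)\coloneqq\frac{|\Gamma_{G_i}(S)|}{p_i^{|S|}n}.
\]
We stop if some $Y_i(S)$ differs from $Y_0(S)$ by more than $1/\log n$, or if the oscillation of $d_{G_i}$ exceeds that of $d_G$ by more than $n^{0.6}$.
Until then, Claim~\ref{claim:boost} applies with $\eta=O(n^{b_3-b})$.

By (ii) and Azuma's inequality, w.v.h.p.\ we do not stop for the second reason.
By (i) and (iii), the expected number of vertices which leave $\Gamma(S)$ in step $i$ is
\[
(1\pm O(\eta))\,|S|\,z_i\,|\Gamma_{G_{i-1}}(S)|\pm O(1/(p_in)).
\]
Since $p_i=(1-z_i)p_{i-1}$, the conditional expectation of $Y_i(S)-Y_{i-1}(S)$ is $O(\eta z_i+n^{-3/2})$.
Moreover, at most $h\Delta$ vertices leave $\Gamma(S)$ in one step, so $|Y_i(S)-Y_{i-1}(S)|\le n^{-0.9}$.
By Azuma's inequality, w.v.h.p.\ each $Y_i(S)$ stays within $O(\eta\log n+n^{-1/3})$ of $Y_0(S)$.
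So w.v.h.p.\ we never stop.
\end{proof}

\section{Proof of Lemma~\ref{lem:absorb}}

We first build the absorber as an abstract structure on $V\coloneqq V(G)$ and further \emph{new} vertices, and then place it in $G$.
Let a vertex of type $\tau$ have degree $r\ge1$ and neighbours of degrees $s_1,\dots,s_r$.

\subsection{Switches}

A \emph{switch} of order $k$ has distinct \emph{terminals} $u_1,\dots,u_k,v_1,\dots,v_k$.
Take a prime $m>\max\{k,\Delta\}$ and new vertices $W\coloneqq([r]\times\ZZ_m)\setminus\{(1,0)\}$.
For $i\in\ZZ_m$ and $j\in[k]$, define the \emph{line}
\[
\ell_{i,j}\coloneqq\{(x,i+xj):x\in[r]\},
\]
where $(1,0)$ is replaced by $v_j$ if it occurs.
For fixed $j$, the lines partition $W\cup\{v_j\}$.
For fixed $i$, they are pairwise disjoint.
No pair of vertices lies in two lines.
The \emph{private edges} of the switch are all pairs between $\{u_1,\dots,u_k\}$ and $W$, and all pairs inside lines.

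The switch has $m$ \emph{slots}, indexed by $i\in\ZZ_m$, which will be given to $m$ different graphs.
The graph in slot $i$ supplies vertices $y_1,\dots,y_k$ of type $\tau$ which are far apart.
The neighbours of $y_j$ are mapped onto $\ell_{i,j}$, with a neighbour of degree $s_x$ going to the $x$-th point.
A \emph{state} of the switch is a permutation $\pi$ of $[k]$.
In this state, $y_j$ is mapped to $u_{\pi(j)}$ in all $m$ graphs simultaneously.

The $m$ stars centred at $u_{\pi(j)}$ then cover each edge from this vertex to $W\cup\{v_j\}$ exactly once.
Edges inside the neighbourhoods of the $y_j$ go to distinct pairs inside lines, whatever the state.
So the switch covers a fixed set of its private edges together with the \emph{terminal edges} $u_{\pi(j)}v_j$, for $j\in[k]$.
Changing the state affects no other edge of the graphs.

\subsection{Cells}

Switches can be combined to cover any subgraph with prescribed degrees.

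\begin{claim}\label{claim:cell}
Let $F_0\subseteq F$ be graphs of bounded size.
There are $O(1)$ switches of bounded order, whose terminals are vertices of $F$ or new vertices, and a set $P$ of edges, each containing a new vertex, with the following property.
For every $F'\subseteq F$ with $d_{F'}=d_{F_0}$, the states can be chosen so that the terminal edges covered are those of $F'\cup P$, each exactly once.
\end{claim}

We call this structure a \emph{cell}, the edges of $F$ its \emph{ports}, and $F_0$ its \emph{reference set}.

\begin{proof}
List the possible graphs $F'\neq F_0$ as $F_2,\dots,F_k$.
For each edge $uv$ of $F_0$, take a switch of order $k$ with $u_1=u$, $v_1=v$ and all other terminals new.
Changing its state from the identity to the transposition $(1\,j)$ changes the covered edges by
\[
-uv+(uv_j-v_ju_j+u_jv).
\]
Fix $j$.
Start with the signed graph $F_j-F_0$, and replace each of its negative edges $-uv$ by the corresponding path $-uv_j+v_ju_j-u_jv$.
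The result $Z_j$ has zero degrees, so it splits into closed trails whose signs alternate.

For each such trail $x_1\dots x_{2\ell}$, add a cycle $x'_1\dots x'_{2\ell}$ of new vertices and a new vertex $o$.
Consider the $4$-cycles $x_ix_{i+1}x'_{i+1}x'_i$ and $ox'_{2i-1}x'_{2i}x'_{2i+1}$.
Give each of them alternating signs, so that in the former $x_ix_{i+1}$ has its sign in $Z_j$, and in the latter each edge $x'_ix'_{i+1}$ has the opposite sign to $x_ix_{i+1}$.
Every added edge lies in two of these $4$-cycles, with opposite signs.
So the signed $4$-cycles sum to $Z_j$.
For each of them, take a switch of order $2$ which covers its negative edges in the identity state and its positive edges in the other state.

When all switches are in the identity state, they cover $F_0$ and a set $P$ as required, and no edge is covered twice.
Now apply $(1\,j)$ at the edges of $F_0-F_j$, and change the states of the switches built for $Z_j$.
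The total change is $F_j-F_0$, so the switches cover exactly $F_j\cup P$.
\end{proof}

\subsection{The network}

We need a sparse family which generates the even subgraphs of $R$ modulo $2$; compare the integral absorber in~\cite{Ke}.

\begin{claim}\label{claim:triples}
There is a family $\cT$ of triples in $V$, with each vertex in $O(n^{1-b_1/2})$ of them, such that every subgraph of $R$ with even degrees is a sum modulo $2$ of triangles on triples from $\cT$.
\end{claim}

\begin{proof}
Take $V=V_0\supseteq V_1\supseteq\cdots$, where $|V_1|=n^{1-b_1/2}$ and $|V_{i+1}|=\lceil|V_i|/2\rceil$ for $i\ge1$, ending with a single vertex.
Take maps $\pi_i\colon V_i\to V_{i+1}$ whose fibres are as equal in size as possible.
For each edge $xy$ of $R$ (if $i=0$) and each pair $xy$ in $V_i$ (if $i\ge1$), include the sets $\{x,y,\pi_ix\}$ and $\{y,\pi_ix,\pi_iy\}$ whenever they have three elements.
A vertex lies in $O(n^{b_1/2}\cdot n^{1-b_1}+\sum_{i\ge1}|V_i|)$ triples, as required.

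Modulo $2$, and ignoring loops, the two triangles sum to the closed walk $x,y,\pi_iy,\pi_ix$.
Sum this over the edges of a graph on $V_i$ with even degrees.
The edges $\{x,\pi_ix\}$ cancel, so the graph is equivalent to its image under $\pi_i$, which has even degrees and lies on $V_{i+1}$.
At the last level the image is empty.
\end{proof}

We take one cell for each edge of $R$ and one for each triple in $\cT$, and call this edge or triple its \emph{base}.
The cell of an edge $e$ has $e$ as a port, which lies in its reference set if and only if $e\in L_0$.

All other ports come from links.
An \emph{$xy$-link} from one cell to another, where $x=y$ is allowed, is a walk $xuvy$ with new vertices $u,v$.
Its three edges are ports of both cells.
The edges $xu$ and $vy$ lie in the reference set of the first cell, and $uv$ lies in that of the second.
\emph{Flipping} the link exchanges these roles.
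It transfers $\one_x+\one_y$ from the degree function of the first cell to that of the second, and changes no degree at $u$ or $v$.
We add the following links.
\begin{itemize}
\item For each pair $xy$ of distinct vertices, order the cells whose base contains $x$ and $y$, and join consecutive cells by an $xy$-link.
\item For each vertex $x$, take a multigraph of bounded degree on the cells whose base contains $x$, in which every set $S$ of at most half of these cells has at least $|S|$ edges leaving it.
Such multigraphs exist on any number of vertices (see~\cite{HLW}).
For each of its edges, add two $xx$-links in each direction.
\end{itemize}
Every cell has boundedly many ports.

\begin{claim}\label{claim:network}
Let $L\subseteq R$ with $d_L=d_{L_0}$, and let the cell of each $e\in R$ be assigned $e$ exactly when $e\in L$.
Then links can be flipped so that, in every cell, the assigned ports have the same degrees as the reference set.
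\end{claim}

\begin{proof}
By Claim~\ref{claim:triples}, the symmetric difference $L\triangle L_0$ is the sum modulo $2$ of the triangles of some $\cT'\subseteq\cT$.
Call a cell \emph{odd} if its base is in $L\triangle L_0$ or in $\cT'$.
For each pair $xy$, an even number of odd cells have a base containing $x$ and $y$.
Flip an $xy$-link if it is preceded, in the chosen order, by an odd number of odd cells.
Then such a cell meets an odd number of flipped $xy$-links if and only if it is odd.

For a cell and a vertex $x$ of its base, consider the difference between the current degree and the reference degree at $x$.
It is even, both for edges and for triples, and it is at most $4$ in absolute value.
For fixed $x$ these differences sum to $d_L(x)-d_{L_0}(x)=0$.
Half of their sum over a set $S$ of cells is therefore at most twice the number of edges leaving $S$ in the multigraph at $x$.
By the integral max-flow min-cut theorem, they can all be cancelled by flipping $xx$-links, each of which transfers degree $2$.
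\end{proof}

By Claims~\ref{claim:cell} and~\ref{claim:network}, for every such $L$ the switches can be set to cover exactly $L$ together with a fixed set of other edges, each edge once.

\subsection{Placing the absorber}

Consider the abstract graph formed by the link edges, the sets $P$ and the private edges of the switches.
Each of its edges contains a new vertex.
There are $O(n^{2-b_1/2})$ new vertices, each of degree $O(1)$, which we may assume is less than $h$.
Each vertex of $V$ has degree $O(n^{1-b_1/2})$.

Map the new vertices into $V$ one at a time, starting with those of the links.
We require that the edges go to distinct edges of $G-R$, that the map is injective on each cell, and that no vertex of $V$ receives more than $n^{1-b_1/3}$ new vertices.
At each step, the images of the neighbours already placed have at least $p^hn/2$ common neighbours in $G-R$.
Of these, $O(n^{1-b_1/6})$ are full, $O(n^{1-b_1/3})$ would repeat an edge, and $O(1)$ would violate injectivity.
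So a choice is always available.
Afterwards, each vertex of $V$ lies in $O(n^{1-b_1/3})$ switches.

Next choose independent uniformly random patterns $a_i$ for $i\in I$.
A slot is \emph{compatible} with $H_i$ if $a_i$ takes the value $r$ on $u_1,\dots,u_k$, and the value $s_x$ on the $x$-th point of each line of the slot.
This has probability $\Omega(1)$.
So we may assume that every slot is compatible with $\Omega(|I|)$ graphs, that every pair $(G,a_i)$ is $p$-typical, and that $\sum_ia_i$ has oscillation at most $n^{0.6}$.

Give the slots to compatible graphs one at a time.
We require that the slots given to one graph belong to different, vertex-disjoint switches, and that no graph receives more than $n^{1-b_1/5}$ slots.
These rules exclude $O(n^{1-b_1/3}+n^{1-3b_1/10})=o(|I|)$ graphs at each step, so this is possible.

In each $H_i$, choose the required vertices of type $\tau$ at distance at least $4$ from each other.
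Let $X_0$ be the union of their closed neighbourhoods, and map $X_0$ as the slots prescribe, with every switch in the identity state.
This map respects $a_i$, and every edge of $H_i[X_0]$ is covered by a switch.
Use Lemma~\ref{lem:embed}(i) to extend these maps one at a time, avoiding $R$, all edges placed above, and the earlier copies.
The lemma applies because $|X_0|=O(n^{1-b_1/5})$ and the avoided graph has maximum degree $O(n^{1-b_1/4})$.

The union of the resulting copies is $A\cup L_0$ for some $A\subseteq G-R$, and $d_A+d_{L_0}=\sum_ia_i$.
For every $L\subseteq R$ with $d_L=d_{L_0}$, changing the states of the switches turns these copies into a decomposition of $A\cup L$.\qed

\end{document}
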